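\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all,cmtip]{xy}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{defin}[lemma]{Definition}
\newtheorem*{notation}{Notation}
\newtheorem*{terminology}{Terminology}
\newtheorem*{convention}{Convention}
\theoremstyle{remark}
\newtheorem{exam}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\hocolim}{hocolim}
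\DeclareMathOperator*{\holim}{holim}
\newcommand{\ind}[1]{\mathrel{\downarrow_{#1}}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Dinj}{\Delta_{\mathrm{inj}}}
\newcommand{\FOLiso}{\mathrm{FOL}_{\cong}}

\title{Homotopy Types of First-Order Theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The models of a complete first-order theory form a category whose classifying space has the Lascar group as its fundamental group. Campion, Cousins and Ye, all of whose examples were aspherical, asked which homotopy types arise in this way. We answer their question for stable theories: the homotopy types that arise are exactly the connected profinite ones. First, we realize each of these by a theory with a tower of isomorphism sorts. Second, we extract such a tower from any stable theory and prove that it satisfies the Kan condition. Finally, we show that the answer changes without stability: the suspension of every connected finite complex, and in particular every sphere of dimension at least two, arises from an $\aleph_0$-categorical theory.
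\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Every complete first-order theory $T$ has a homotopy type, namely the classifying space $|\Mod(T)|$ of its category of models and elementary embeddings. Campion, Cousins and Ye \cite{CCY} proved that the fundamental group of this space is the Lascar group of $T$. All the spaces they computed were aspherical, and they asked which homotopy types are of the form $|\Mod(T)|$. As far as we know, no example with a non-trivial higher homotopy group has been published since.

In this paper we answer their question for stable theories. Our main result (Theorem \ref{main}) is that \emph{a connected space is the homotopy type of a stable theory if and only if it is profinite}, i.e.\ a cofiltered homotopy limit of $\pi$-finite spaces. In particular, a countable connected complex is the homotopy type of a stable theory if and only if all its homotopy groups are finite.

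The starting point is the idea behind Tsementzis's first-order logic with isomorphism ($\FOLiso$) \cite{Ts}. There a homotopy type is described by a tower of dependent sorts, consisting of points, isomorphisms between points, and so on, and this tower is governed by first-order rules. We read such a description in ordinary set-theoretic semantics. For a simplicial profinite group $G$ we obtain a classical theory $T_G$ whose models are presentations of homotopy $G$-torsors. Passing to the classifying space then forgets the presentation, and what remains is $BG$.

For the converse we build a tower of isomorphism sorts out of an arbitrary stable theory. Its points are models, and an isomorphism between two models is a third model in which they sit independently. Stability implies that this tower satisfies the Kan condition, which here takes the place of the J-rule of $\FOLiso$. It follows that homotopy classes have ultraproducts, and this makes the homotopy groups compact. An induction on dimension shows that they are profinite.

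Finally, we weaken the Kan condition so as to reach unstable theories. We prove that \emph{the suspension of every connected finite complex is the homotopy type of an $\aleph_0$-categorical theory} (Theorem \ref{suspensions}). Thus the sphere $S^2$ is the homotopy type of a first-order theory, but of no stable one. We do not obtain a classification for arbitrary theories.

\vspace{0.3cm}

\textbf{Related Work.} The closest earlier results are those of \cite{CCY} and of Campion and Ye \cite{CY}, who realize every homotopy type by an abstract elementary class. Haine \cite{Ha} equips $|\Mod(T)|$ with a condensed structure, which we use, and Mair and Ye \cite{MY} propose the higher homotopy types of theories as a subject for study. From \cite{Ts}, which builds on Makkai's FOLDS \cite{Mak}, we take the idea described above but no theorem, and we use simplices where it uses globes.

The relation between finite covers, groupoids and amalgamation in stable theories is due to Hrushovski \cite{Hr}, and the simplest of the theories $T_G$ are familiar from that subject. Goodrick, Kim and Kolesnikov \cite{GKK} attach homology groups to a strong type and show that these are profinite under a uniqueness hypothesis in lower dimensions. They work with algebraically closed sets, whereas we need Shelah's independent systems of models \cite{Sh}. The functor in the proof of Theorem \ref{fraisse} is a Kat\v{e}tov functor in the sense of \cite{KM}. The labelled trees of Section \ref{examples} are decorated $D$-sets \cite{AN}, and are closely related to the kaleidoscopic construction of \cite{DMW}.

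\vspace{0.3cm}

\textbf{Outline of the Paper.} Section \ref{prelim} collects what we need about classifying spaces. In Section \ref{torsors} we define $T_G$ and compute its homotopy type. In Section \ref{systems} we construct the isomorphism sorts of a stable theory, and in Section \ref{stable} we use them to prove the main theorem. Section \ref{rules} gives a general construction of $\aleph_0$-categorical theories, which Section \ref{examples} applies to spheres and suspensions.

\section{Preliminaries on Classifying Spaces}\label{prelim}

We take for granted the basics of forking in stable theories \cite{Sh} and of simplicial homotopy theory \cite{May}.

\begin{convention}
Theories are complete and many-sorted, with non-empty sorts. Languages and models belong to a fixed universe, and classifying spaces are formed in a larger one. Spaces are considered up to weak equivalence.
\end{convention}

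\begin{defin}[Homotopy Type of a Theory]
We write $\Mod(T)$ for the category of models of $T$ and elementary embeddings. The \textbf{homotopy type of $T$} is its classifying space $|\Mod(T)|$.
\end{defin}

This space is connected, since any two models embed in a third. We will compute it using three standard facts. A natural transformation induces a homotopy. The classifying space of a Grothendieck construction is the corresponding homotopy colimit \cite{Th}. In particular, a fibration or opfibration of categories with contractible fibres induces an equivalence.

\begin{terminology}
A \emph{semi-simplicial set} is a functor $Z\colon \Dinj^{\mathrm{op}}\to \mathrm{Set}$. Since $\Dinj^{\mathrm{op}}$ is an inverse category, this is a structure for a FOLDS signature in which each simplex depends on its faces. We call $Z$ \emph{Kan} if every horn of dimension $\geq 1$ has a filler. In that case $Z$ underlies a simplicial Kan complex \cite{RS}. We say that $Z$ \emph{has cones} if the inclusion of each finite subcomplex extends to the cone on that subcomplex. In that case $|Z|$ is contractible.
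\end{terminology}

\begin{lemma}\label{descent}
Let $Z$ be a functor from a category $\cC$ to semi-simplicial sets with contractible values, and let $\cC_n$ be the category of pairs $(c,z)$ with $z\in Z(c)_n$. Then $|\cC|\simeq \hocolim_{[n]\in\Dinj^{\mathrm{op}}}|\cC_n|$.
\end{lemma}
\begin{proof}
Compute the homotopy colimit of $(c,n)\mapsto Z(c)_n$ in the two possible orders.
\end{proof}

\begin{defin}[Profinite Space]
A space is \textbf{$\pi$-finite} if it has finitely many components and finitely many non-trivial homotopy groups, all finite. It is \textbf{profinite} if it is the homotopy limit of a cofiltered diagram of $\pi$-finite spaces.
\end{defin}

\begin{notation}
For a simplicial profinite group $G$ we write $BG$ for the classifying space of the underlying simplicial discrete group. We call a normal simplicial subgroup $U\subset G$ \emph{open} if each $U_m$ is open. For an open normal subgroup $V\subset G_n$ the formula
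\begin{equation}\label{opens}
U_m=\bigcap_{\theta\colon [n]\to[m]}(\theta^*)^{-1}(V)
\end{equation}
defines an open $U$ with $U_n\subset V$. Hence $G=\lim_U G/U$.
\end{notation}

Recall that homotopy groups commute with cofiltered homotopy limits of $\pi$-finite spaces, and with cofiltered limits of simplicial profinite groups. The next lemma is presumably known; for $\pi$-finite spaces see \cite{El}.

\begin{lemma}\label{strict}
Every connected profinite space is equivalent to $BG$ for some simplicial profinite group $G$.
\end{lemma}
\begin{proof}
First let $F$ be a levelwise free simplicial group with finite homotopy groups. Let $U$ range over its normal simplicial subgroups of levelwise finite index. By (\ref{opens}), $\widehat F=\lim F/U$ is the levelwise profinite completion. We have $\pi_0F=\pi_0(F/U)$ for small $U$.

For a finite $\pi_0F$-module $A$ we have $H^q(F_p;A)=\operatorname{colim}_U H^q(F_p/U_p;A)$. This is clear for $q\leq 1$, and both sides vanish for $q\geq 2$ because $F_p$ is free and $\widehat F_p$ is projective. The spectral sequence of a simplicial space now shows that $BF\to\{B(F/U)\}_U$ is an isomorphism on cohomology with finite local coefficients. By \cite[Theorem 4.3]{AM}, such a map between pro-spaces with finite homotopy groups, being also an isomorphism on $\pi_1$, is an isomorphism on all homotopy pro-groups. Thus $F\to\widehat F$ is a weak equivalence.

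Now let $X=\holim X_\alpha$ be connected and profinite. We may take the diagram to be strict, pointed and indexed by a directed poset. Let $F_\alpha$ be the Kan loop group of a functorial reduced model of the base component of $X_\alpha$, and let $G=\lim\widehat F_\alpha$. Then $BG\to\holim B\widehat F_\alpha\simeq X$ is an isomorphism on homotopy groups.
\end{proof}

\section{Theories with Isomorphism Sorts}\label{torsors}

Fix a simplicial profinite group $G$. We first define the theory $T_G$ (Definition \ref{TG}), then describe its models (Lemma \ref{TGmodels}), and finally compute its homotopy type (Theorem \ref{realize}).

\begin{notation}
For a set $I$ we write $EI$ for the simplicial set $[n]\mapsto I^{n+1}$. It is contractible if $I\neq\varnothing$.
\end{notation}

\begin{defin}[Theory of $G$-torsors]\label{TG}
The signature of $T_G$ has a sort $O$ and \textbf{isomorphism sorts} $P^U_n$, for $n\geq 0$ and $U\subset G$ open. It has function symbols for vertices $P^U_n\to O$, for faces and degeneracies, for the action of each element of $G_n/U_n$ on $P^U_n$, and for projections $P^U_n\to P^{U'}_n$ when $U\subset U'$. The axioms say:
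\begin{enumerate}
\item $O$ is infinite.
\item $P^U$ is a simplicial set with a simplicial right action of $G/U$. The vertices define an invariant simplicial map $P^U\to EO$, and each fibre of $P^U_n\to O^{n+1}$ is a $G_n/U_n$-torsor.
\item The projections are equivariant simplicial maps over $EO$, and form an inverse system.
\end{enumerate}
These axioms are first-order because the groups $G_n/U_n$ are finite.
\end{defin}

\begin{exam}\label{groupoid}
Let $G$ be the nerve of $\Z/2$. All sorts are interpretable in those with $U=1$, so we drop $U$. Then $P_0=O$, and $P_1(x,y)$ is a two-element sort of isomorphisms $x\cong y$. The degeneracy picks out reflexivity, $P_2$ is the graph of composition, and the higher sorts are definable from these. Thus $T_G$ is the theory of a connected groupoid with infinitely many objects and vertex group $\Z/2$. This is the kind of structure that $\FOLiso$ puts on a sort of $h$-level $3$.
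\end{exam}

\begin{lemma}\label{TGmodels}
$T_G$ is complete and totally transcendental. The category $\Mod(T_G)$ is equivalent to the category $\cC$ whose objects are infinite sets, and whose morphisms $I\to J$ are pairs $(f,g)$ of an injection $f\colon I\to J$ and an element $g\in\Hom(EI,G)$, with composition
\[
(f',g')\circ(f,g)=\big(f'f,\ (g'\circ Ef)\cdot g\big).
\]
\end{lemma}
\begin{proof}
Take a model with $O=I$. A cofiltered limit of non-empty finite sets is non-empty, so $P=\lim P^U$ is a principal $G$-bundle over $EI$, and $P^U=P/U$. Hence models are principal bundles, and embeddings are bundle maps covering injections.

A principal bundle is a Kan fibration, and $EI'\subset EI$ is anodyne for $\varnothing\neq I'\subset I$. So every section over $EI'$ extends to $EI$. It follows that every model is isomorphic to some $EI\times G$, and that every embedding is isomorphic to an inclusion $EI'\times G\subset EI\times G$.

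The structure $EI\times G$ is interpretable, uniformly in $I$, in the pure set $I$ together with finite sorts of named elements. Therefore $T_G$ is complete and totally transcendental, and all its embeddings are elementary. Finally, the bundle maps $EI\times G\to EJ\times G$ are the maps $(\sigma,x)\mapsto(f\sigma,g(\sigma)x)$.
\end{proof}

\begin{theo}[``Set models present the space of torsors'']\label{realize}
$|\Mod(T_G)|\simeq BG$.
\end{theo}
\begin{proof}
Let $Z(I)_n$ be the set of injections $a\colon[n]\to I$. Since $I$ is infinite, $Z(I)$ has cones, so Lemma \ref{descent} applies to $\cC$. Regard $H_n=\Hom(E[n],G)$ as a category with one object, and define
\[
\rho\colon\cC_n\to H_n,\qquad \rho\big((f,g)\colon (I,a)\to (J,fa)\big)=g\circ Ea .
\]
These functors are natural in $[n]$. We show that they induce equivalences.

For an object $(I,a)$, let $r_I\colon I\sqcup\omega\to I$ be the retraction sending $\omega$ to $a(0)$. Define an endofunctor $\Phi$ of $\cC_n$ by
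\[
\Phi(I,a)=(I\sqcup\omega,a),\qquad \Phi(f,g)=(f\sqcup 1,\ g\circ Er_I).
\]
Likewise let $r\colon[n]\sqcup\omega\to[n]$ be the retraction sending $\omega$ to $0$. Define $s\colon H_n\to\cC_n$ by sending the unique object to $[n]\sqcup\omega$ and $h$ to $(1,h\circ Er)$. Then $\rho s=1$. The inclusions of $I$ and of $[n]\sqcup\omega$ into $I\sqcup\omega$, with trivial second component, are natural transformations $1\to\Phi\leftarrow s\rho$. So $\rho$ induces an equivalence.

We conclude that $|\cC|\simeq\hocolim_n BH_n\simeq BH$. Restriction along $\Delta^n\subset E[n]$ is a homomorphism $H\to G$, and it is a trivial fibration because $G$ is a Kan complex \cite[Proposition 1.20]{JT}.
\end{proof}

\begin{exam}
The theory of Example \ref{groupoid} has the homotopy type $K(\Z/2,2)$. So a totally categorical theory need not be aspherical.
\end{exam}

\section{Isomorphism Sorts of a Stable Theory}\label{systems}

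We now go in the opposite direction. To a stable theory $T$ we attach a semi-simplicial set $Z$ (Definition \ref{Zdef}). We prove that it is Kan (Proposition \ref{kan}) and that it has the homotopy type of $T$ (Proposition \ref{Zmod}).

\begin{convention}
In this section $T$ is stable. We assume $T=T^{\mathrm{eq}}$, which does not change $\Mod(T)$ up to equivalence. We put $\kappa=|T|$, work in a sufficiently saturated and homogeneous model, and write $A\ind{C}B$ for non-forking independence. An \emph{enumerated model} is a tuple with $\kappa$ entries of each sort, repetitions allowed, which lists an elementary submodel. A \emph{complex} is a finite family of non-empty finite sets closed under non-empty subsets, and $\partial t$ is the complex of proper non-empty subsets of $t$.
\end{convention}

\begin{defin}[Independent System]
A \textbf{system} on a complex $D$ is a family of enumerated models $(m_t)_{t\in D}$ whose underlying models satisfy $M_u\subset M_t$ for $u\subset t$. For a subcomplex $A$ put $M_A=\bigcup_{t\in A}M_t$. The system is \textbf{independent} if $M_A\ind{M_{A\cap B}}M_B$ for all subcomplexes $A,B\subset D$.
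\end{defin}

There is no base model, so distinct vertices are independent over $\varnothing$.

\begin{lemma}\label{step}
Let $t$ be maximal in $D$ and put $D'=D\setminus\{t\}$. A system on $D$ is independent if its restriction to $D'$ is independent and $M_t\ind{M_{\partial t}}M_{D'}$.
\end{lemma}
\begin{proof}
Given $A$ and $B$, write $A',B'$ for their intersections with $D'$. By symmetry we may assume $t\in A$. Then $\partial t\subset A'$, so $M_t\ind{M_{A'}}M_{B'}$. By the hypothesis on $D'$ and transitivity, $M_A\ind{M_{A'\cap B'}}M_{B'}$. If $t\notin B$ this is the claim. If $t\in B$, the claim follows by moving $M_t$ into the base.
\end{proof}

In particular an independent system on $D'$ always extends to $D$: take any enumerated model containing $M_{\partial t}$ and realize a non-forking extension of its type over $M_{\partial t}$. We call this a \emph{free step}.

\begin{terminology}
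A complex $D$ is a \emph{cone with apex $k$} if it contains $\{k\}$ and is closed under $t\mapsto t\cup\{k\}$.
\end{terminology}

In an independent system on a cone, the models $M_{u\cup\{k\}}$ form a stable system in Shelah's sense, with base model $M_{\{k\}}$. We can therefore use the following \cite[Chapter XII, \S2]{Sh}.

\begin{fact}[Shelah]\label{TV}
Take an independent system on a cone $D$ with apex $k$. Let $t$ be any set containing $k$, and let $A=\{u\in D\mid u\subset t\}$. Then every formula with parameters in $M_A$ which is satisfied by a tuple from $M_D$ is satisfied by a tuple from $M_A$.
\end{fact}

\begin{lemma}\label{unique}
The type of an independent system on a cone $D$ is determined by the types $\tp((m_u)_{u\subset t})$ for $t\in D$.
\end{lemma}
\begin{proof}
We argue by induction on $D$, the case of a single vertex being trivial. Let $t$ be maximal in $D$, so that $k\in t$. Let $D'$ be the cone obtained by removing $t$ and $t\setminus\{k\}$, and put $A=\{u\in D'\mid u\subset t\}$.

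We claim that $\tp(M_{D'}/M_A)$ is stationary. Let $e\in\acl(M_A)\cap\dcl(M_{D'})$. Write $e=f(b)$ with $f$ a $\varnothing$-definable function and $b$ in $M_{D'}$, and let $\theta$ isolate $\tp(e/M_A)$. By Fact \ref{TV}, $\theta(f(b'))$ holds for some $b'$ in $M_A$, and so $e\in\dcl(M_A)$. Applying this to codes of finite sets, we see that every tuple in $\acl(M_A)$ has the same orbit over $M_{D'}$ as over $M_A$. Hence $\tp(M_{D'}/M_A)$ implies $\tp(M_{D'}/\acl(M_A))$, which proves the claim.

Now take two independent systems with the same types on all simplices. After an automorphism they agree on the faces of $t$. By induction their restrictions to $D'$ have the same type over $M_A$. Both restrictions are independent from $M_t$ over $M_A$, so by the claim they have the same type over $M_t$.
\end{proof}

\begin{defin}\label{Zdef}
Let $Z_n$ be the set of types over $\varnothing$ of independent systems on the complex of all non-empty subsets of $[n]$. Restriction makes $Z$ a semi-simplicial set, the \textbf{isomorphism complex} of $T$.
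\end{defin}

\begin{prop}[``Isomorphisms compose'']\label{kan}
$Z$ is Kan.
\end{prop}
\begin{proof}
A horn in $Z$ is a compatible family of types $p_t$ indexed by the complex $\Lambda^n_k$, which is a cone with apex $k$. We realize them simultaneously by an independent system. Starting from a realization of $p_{\{k\}}$, we adjoin the pairs $t\setminus\{k\},t$, for $k\in t\in\Lambda^n_k$, in order of increasing size.

Let $D'$ be the cone realized so far, and put $A=\{u\in D'\mid u\subset t\}$. By Lemma \ref{unique} there is a realization of $p_t$ which agrees with our system on $A$. We may choose it so that $M_t\ind{M_A}M_{D'}$. For $u=t\setminus\{k\}$ the type $p_t$ gives $M_u\ind{M_{\partial u}}M_A$, and so $M_u\ind{M_{\partial u}}M_{D'}$ by transitivity. Also $M_t\ind{M_{\partial t}}M_{D'}\cup M_u$. Two applications of Lemma \ref{step} show that the enlarged system is independent.

Once the horn is realized, we adjoin $[n]\setminus\{k\}$ and $[n]$ by free steps.
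\end{proof}

\begin{notation}
A simplex $z\in Z_n$ determines its top model $M_z$ up to canonical isomorphism. This defines a functor $\mu\colon\Dinj/Z\to\Mod(T)$ on the category of simplices of $Z$. For each set $I$ we similarly obtain $\mu^I\colon\Dinj/Z^I\to\Mod(T)^I$.
\end{notation}

\begin{prop}\label{Zmod}
Suppose that $\acl(\varnothing)$ is not an elementary submodel. Then for every set $I$ the functor $\mu^I$ induces an equivalence $|Z^I|\simeq|\Mod(T)^I|$.
\end{prop}
\begin{proof}
Fix a countably incomplete $\kappa^+$-good ultrafilter, so that every ultrapower $N^*$ is $\kappa^+$-saturated \cite[\S6.1]{CK}. Let $\mathcal S\subset\Mod(T)^I$ be the full subcategory of families of $\kappa^+$-saturated models. The natural embedding $N\to N^*$ shows that this inclusion induces an equivalence.

Let $\mathcal D$ be the category of triples $(z,N,\mu^I(z)\to N)$ with $N\in\mathcal S$. Its two evident functors to $\Mod(T)^I$ are related by a natural transformation. So it suffices to show that the fibration $\mathcal D\to\Dinj/Z^I$ and the opfibration $\mathcal D\to\mathcal S$ have contractible fibres.

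The fibre over $z$ is contracted by the natural zigzag $N\to N^*\leftarrow\mu^I(z)^*$. The fibre over $(N_i)_{i\in I}$ is the category of simplices of $\prod_iZ(N_i)$, where $Z(N_i)_n$ is the set of independent systems on $[n]$ inside $N_i$. Having cones is preserved by products, so it is enough to show that $Z(N_i)$ has cones.

A model independent from itself equals $\acl(\varnothing)$. By hypothesis, therefore, every simplex of $Z(N_i)$ has distinct vertices, and hence distinct faces. Let $K$ be a finite subcomplex. Choose a model for a new last vertex $*$, and then a model for $\sigma\cup\{*\}$ for each simplex $\sigma$ of $K$, in order of dimension. Choose each one to contain the models on its boundary and to be independent, over their union, from all models in $K$ and all models chosen earlier. By saturation this can be done inside $N_i$. By Lemma \ref{step}, each $\sigma\cup\{*\}$ is a simplex of $Z(N_i)$.
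\end{proof}

\begin{cor}\label{products}
For every stable $T$ and every set $I$, the map $|\Mod(T)^I|\to|\Mod(T)|^I$ is an equivalence.
\end{cor}
\begin{proof}
Homotopy groups of Kan complexes commute with products. So Propositions \ref{kan} and \ref{Zmod} give the result unless $\acl(\varnothing)$ is an elementary submodel. In that case the natural inclusion of $\acl(\varnothing)$ deforms $\Mod(T)^I$ onto a groupoid equivalent to $\mathrm{Aut}(\acl(\varnothing))^I$, and the result is clear.
\end{proof}

\section{Homotopy Types of Stable Theories}\label{stable}

We first use Corollary \ref{products} to put a compact topology on the homotopy groups of a stable theory (Lemma \ref{compact}). We then show that this topology is profinite (Proposition \ref{profgroups}) and deduce the main theorem.

\begin{terminology}
A \emph{condensed space} is a presheaf of spaces on extremally disconnected compact Hausdorff spaces which takes finite coproducts to products. Every such test space is a retract of a Stone--\v{C}ech compactification $\beta I$. We call a condensed space $X$ \emph{compact} if $X(\beta I)\to X(*)^I$ is an equivalence for every set $I$.
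\end{terminology}

Compact condensed spaces are closed under limits. If $X$ is compact and pointed, then the condensed group $S\mapsto\pi_nX(S)$ sends $\beta I$ to $(\pi_nX(*))^I$. This makes $\pi_nX(*)$ an algebra for the ultrafilter monad, that is, a compact Hausdorff space \cite{Man}. We write $\pi_nX$ for the resulting compact group. By naturality, induced homomorphisms and the action of $\pi_1X$ are continuous.

\begin{defin}[cf.\ \cite{Ha}]
Give $T$ a relation symbol for every formula. Let $X_T(S)$ be the classifying space of the category of sheaves of structures on $S$ whose stalks are models of $T$. Pullback of sheaves makes $X_T$ a condensed space, with $X_T(*)=|\Mod(T)|$.
\end{defin}

\begin{lemma}\label{compact}
If $T$ is stable then $X_T$ is compact.
\end{lemma}
\begin{proof}
Let $j\colon I\to\beta I$ be the inclusion. For a family $M$ of models, the stalks of $j_*M$ are its ultraproducts, and so are models. Thus $j^*\dashv j_*$ is an adjunction between categories of sheaves of models, and $j^*$ induces an equivalence $X_T(\beta I)\simeq|\Mod(T)^I|$. Now apply Corollary \ref{products}.
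\end{proof}

\begin{prop}[``Higher Lascar groups are profinite'']\label{profgroups}
For every stable $T$ and every $n\geq 1$, the compact group $\pi_nX_T$ is profinite.
\end{prop}
\begin{proof}
We argue by induction on $n$, for all stable theories at once. Assume $T=T^{\mathrm{eq}}$, and let $\overline T$ be obtained by naming $\acl(\varnothing)$. Every elementary embedding is bijective on $\acl(\varnothing)$, so $|\Mod(\overline T)|\to|\Mod(T)|$ is a connected covering with group $\mathrm{Aut}(\acl(\varnothing))$. For $n\geq2$ the map $\pi_nX_{\overline T}\to\pi_nX_T$ is therefore a continuous bijection of compact groups.

For $n=1$, a $\varnothing$-definable set with $d$ elements interprets the theory of a $d$-element set, and so gives a continuous homomorphism from $\pi_1X_T$ to a finite symmetric group. The joint kernel of these homomorphisms is $\pi_1X_{\overline T}$. So we may assume $T=\overline T$ and write $X=X_T$, and we need to show that $\pi_nX$ is trivial for $n=1$ and profinite for $n\geq2$. If $\acl(\varnothing)$ is an elementary submodel then $\Mod(T)$ has an initial object and we are done. Otherwise Proposition \ref{Zmod} applies.

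Fix $p\in Z_0$. This is the type of an enumerated model, and it is stationary. For $\varnothing\neq t\subset[n]$, let $T_t$ be the complete stable theory obtained by naming independent realizations $(m_i)_{i\in t}$ of $p$, and put $X_t=X_{T_t}$. Forgetting constants makes the $X_t$ a diagram over $X$. Taking homotopy limits gives a square of compact condensed spaces
\[
\xymatrix{
Y^+=\displaystyle\holim_{\varnothing\neq t\subset[n]}X_t\ar[r]\ar[d]&X^{\Delta^n}\ar[d]\\
Y=\displaystyle\holim_{\varnothing\neq t\subsetneq[n]}X_t\ar[r]&X^{\partial\Delta^n}.
}
\]
Concretely, a point of $Y(*)$ is a compatible family of maps $D(t)\to|\Mod(T_t)|$, where $D(t)$ is the nerve of the poset $\{u\mid t\subset u\subsetneq[n]\}$. Points of $Y^+(*)$ are described in the same way, allowing $u=[n]$. Note that $Y^+(*)\simeq|\Mod(T_{[n]})|$ is connected.

Choose degeneracies on $Z$, and let $z_0$ be the degenerate $n$-simplex on $p$. Every $z\in Z_n$ with the same boundary as $z_0$ defines functors $u\mapsto(M_u,(m_i)_{i\in t})$, and hence a point of $Y^+(*)$. The image $y\in Y(*)$ of this point does not depend on $z$, and its image in $X(*)^{\Delta^n}$ is the image of $z$ under $\mu$. By Propositions \ref{kan} and \ref{Zmod}, these images meet every component of the right-hand fibre over the boundary of $z_0$. Since $Y^+(*)$ is connected, $\pi_1(Y,y)$ acts transitively on the components of the left-hand fibre. Hence it acts transitively on the components of the right-hand fibre, and these form a torsor under $\pi_nX$.

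If $|t|=1$ then $\Mod(T_t)$ has an initial object. For $n=1$ the space $Y(*)$ is therefore contractible, and so $\pi_1X$ is trivial.

Now let $n\geq2$. Since $X(*)$ is simply connected, $\pi_1(X^{\partial\Delta^n})$ acts simply transitively on the components of the right-hand fibre. So we have a continuous surjection
\[
\pi_1(Y,y)\longrightarrow\pi_1(X^{\partial\Delta^n})\cong\pi_nX ,
\]
and it remains to show that $\pi_1(Y,y)$ is profinite.

The space $D(t)$ is the cell dual to $t$ in $\partial\Delta^n$. It is a disc of dimension $n-|t|$ whose boundary is the union of the $D(u)$ with $u\supsetneq t$. Let $Y_k$ be defined like $Y$, using only the $t$ with $|t|\geq k$. We obtain a tower $Y=Y_1\to\dots\to Y_{n+1}=*$ in which $Y_k\to Y_{k+1}$ has fibre $\prod_{|t|=k}\Omega^{n-k}X_t$. The fundamental group of this fibre is $\prod_{|t|=k}\pi_{n-k+1}X_t$. It is trivial for $k=1$, and profinite for $k\geq2$ by the inductive hypothesis. Among compact groups, the profinite ones are closed under quotients, closed subgroups and extensions. So $\pi_1Y_k$ is profinite by descending induction on $k$.
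\end{proof}

To pass from homotopy groups to homotopy types we use the following \cite[\S3.3]{BH}.

\begin{fact}[Barwick--Haine]\label{BHfact}
The functor sending a pro-$\pi$-finite space $\{X_\alpha\}$ to the limit of the constant condensed spaces $X_\alpha$ is fully faithful and preserves limits.
\end{fact}

\begin{theo}[Classification for stable theories]\label{main}
For a connected space $K$ the following are equivalent:
\begin{enumerate}
\item $K$ is the homotopy type of a stable theory.
\item $K$ is profinite.
\item $K\simeq BG$ for a simplicial profinite group $G$.
\item $K$ is the homotopy type of a totally transcendental theory.
\end{enumerate}
\end{theo}
\begin{proof}
Lemma \ref{strict} gives (2)$\Rightarrow$(3). Lemma \ref{TGmodels} and Theorem \ref{realize} give (3)$\Rightarrow$(4), and (4)$\Rightarrow$(1) is immediate.

For (1)$\Rightarrow$(2), let $\mathcal P$ be the essential image of the functor in Fact \ref{BHfact}. It is closed under limits, and it suffices to show that $X=X_T$ lies in $\mathcal P$. Choose a base point. Each $X(S)$ is connected by Lemma \ref{compact}, so $X$ is the limit of an objectwise Postnikov tower. This tower starts at $B\pi_1X$, and $\tau_{\leq n}X$ is the pullback of a diagram
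\[
\tau_{\leq n-1}X\longrightarrow K(\pi_nX,n+1)_{h\pi_1X}\longleftarrow B\pi_1X .
\]
By Proposition \ref{profgroups}, $\pi_nX$ is a profinite module over the profinite group $\pi_1X$. The pair is therefore a cofiltered limit of finite modules $A$ over finite groups $\Gamma$. Comparing homotopy groups at each $\beta I$, we see that the last two terms of the diagram are the limits of the $\pi$-finite spaces $K(A,n+1)_{h\Gamma}$ and $B\Gamma$ respectively. By induction every $\tau_{\leq n}X$ lies in $\mathcal P$, and hence so does $X$.
\end{proof}

\begin{cor}\label{countable}
A countable connected complex is the homotopy type of a stable theory if and only if all its homotopy groups are finite.
\end{cor}
\begin{proof}
A countable profinite group is finite. Conversely, a connected space with finite homotopy groups is the limit of its $\pi$-finite Postnikov sections.
\end{proof}

\section{Theories from Extension Rules}\label{rules}

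We now drop stability and regard a semi-simplicial set $S$ as a signature in its own right, with each simplex a relation that depends on its faces. We isolate a weak form of the Kan condition under which the generic structure for this signature has the homotopy type of $S$.

\begin{terminology}
An \emph{$S$-structure} is a non-empty linear order together with an assignment, compatible with faces, of an element of $S_n$ to each subset of size $n+1$. So the finite $S$-structures are, up to unique isomorphism, the simplices of $S$.
\end{terminology}

\begin{defin}[Extension Rule]
Let $A\subset A\sqcup\{x\}$ be finite $S$-structures. An \textbf{extension rule} for this pair assigns to each finite $S$-structure $B\supset A$ an $S$-structure on $B\sqcup\{x\}$ extending both $B$ and $A\sqcup\{x\}$. It must be natural with respect to embeddings $B\to B'$ over $A$. We call $S$ \textbf{extensible} if it is connected, each $S_n$ is finite, and every such pair has an extension rule.
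\end{defin}

\begin{theo}\label{fraisse}
If $S$ is extensible then $|S|$ is the homotopy type of a countable $\aleph_0$-categorical theory with quantifier elimination.
\end{theo}
\begin{proof}
By adding one point at a time, we can amalgamate finite $S$-structures over a common substructure. Joint embeddability is therefore transitive, and since $S$ is connected any two finite $S$-structures embed in a third. So we have a Fra\"iss\'e class with finitely many structures of each size. The theory $T_S$ of its limit is $\aleph_0$-categorical and eliminates quantifiers. Its models are the $S$-structures in which every one-point extension of a finite substructure is realized.

Fix an extension rule for each isomorphism class of pairs, and fix a linear order on these classes. For an $S$-structure $B$, let $\Lambda(B)$ be the set of one-point extensions of finite substructures $A\subset B$. Order it first by isomorphism class and then lexicographically by $A$. Embeddings $B\to B'$ induce order embeddings $\Lambda(B)\to\Lambda(B')$.

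Define an $S$-structure on $\Phi(B)=B\sqcup\Lambda(B)$ as follows. Given $\lambda_1<\dots<\lambda_k$ in $\Lambda(B)$ and a finite $B_0\subset B$ containing their bases, adjoin $\lambda_1,\dots,\lambda_k$ to $B_0$ in this order, using their rules. Naturality of the rules shows that these finite structures are compatible and that $\Phi$ is a functor. The union $\Phi^\omega(B)$ of the iterates is then a model of $T_S$ which contains $B$ naturally.

Apply Lemma \ref{descent} to $\Mod(T_S)$, with $Z(M)$ the full simplex on the linear order $M$. The category $\cC_n$ is the disjoint union, over $\sigma\in S_n$, of the categories of models $M$ with an embedding $\sigma\to M$. Each of these is contracted by the zigzag $M\to\Phi^\omega(M)\leftarrow\Phi^\omega(\sigma)$. Hence $|\Mod(T_S)|\simeq\hocolim_nS_n\simeq|S|$.
\end{proof}

\begin{prop}[``Finite fibres cost nothing'']\label{covers}
Let $S$ be extensible, and let $K\to|S|$ be a map whose homotopy fibre is connected with finite homotopy groups. Then $K\simeq|P|$ for some extensible $P$.
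\end{prop}
\begin{proof}
Let $S'$ be obtained from $S$ by freely adding degeneracies. An $S'$-structure is a linear order with a convex equivalence relation and an $S$-structure on the quotient. We check that $S'$ is extensible. If $x$ lies in a new class, apply the rule of $S$ to the quotient. Otherwise $x$ is equivalent to a neighbour $a\in A$, and we insert $x$ in the class of $a$, immediately beside $a$ on the prescribed side.

Represent $K\to|S|\simeq|S'|$ by a minimal Kan fibration $P\to S'$. This is a fibre bundle whose fibre is a minimal complex with finite homotopy groups \cite[\S\S9--11]{May}, so each $P_n$ is finite. Choose a filler for each horn lifting problem for $P\to S'$.

Given finite $P$-structures $B\supset A\subset A\sqcup\{x\}$, first apply the rule of $S'$ to their images. To lift the result, let $a=\min A$. We define the simplices on $t\cup\{a,x\}$ and on its face $t\cup\{x\}$ by induction on $t\subset B\setminus\{a\}$. If $t\subset A$ they are prescribed. Otherwise the proper faces containing $a$ are already defined and form a horn, and we take the chosen filler. The result depends only on the structure $A\cup t$, so the rule is natural.
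\end{proof}

\section{Examples and Applications}\label{examples}

By Proposition \ref{covers}, to realize a sphere it is enough to find a simply connected extensible $S$ with the right rational homology. We construct such examples from labelled trees. It is convenient to do so without linear orders.

\begin{defin}[Species]
A \textbf{species} $W$ is a presheaf of finite sets on the category of finite sets and injections, such that $W(A)$ is a singleton for $|A|\leq2$, together with a natural base point $*\in W(A)$.

We call $W$ \textbf{$k$-extensible} if every $w\in W(A\sqcup\{x\})$ with $|A|\geq k$ has an extension rule. Such a rule assigns to each $v\in W(B)$, with $B\supset A$ and $v|_A=w|_A$, a common extension of $v$ and $w$ in $W(B\sqcup\{x\})$, naturally for injections over $A$.

We call $W$ \textbf{good} if it is $1$-extensible and every $w\in W(A)$ with $A\neq\varnothing$ has extensions in $W(A\sqcup J)$ which are natural in the finite set $J$.
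\end{defin}

\begin{notation}
We write $|W|$ for the realization of $[n]\mapsto W([n])$, and $W_A$ for the presheaf $J\mapsto W(A\sqcup J)$. For a presheaf $V$ of rational vector spaces let $C(V)$ be the complex
\[
C(V)_k=V(\{1,\dots,k\})\otimes_{\Sigma_k}\sgn\qquad(k\geq0),
\]
whose differential is the alternating sum of the deletions of one point. We write $C(W)$ for the complex of the linearization $\Q W$, and $h_*(W)$ for its homology.
\end{notation}

Since $C(W)_1\to C(W)_0$ is an isomorphism and $C(W)_2=0$, the groups $h_*(W)$ are also the homology of $C(W)_{\geq3}$.

\begin{lemma}\label{acyclic}
Suppose that the restrictions $V(J\sqcup\{x\})\to V(J)$ have a section natural in $J$. Then $C(V)$ is acyclic, and so is the analogous complex formed without taking coinvariants. The hypothesis holds for $V=\Q W_A$ when $W$ is $1$-extensible and $A\neq\varnothing$.
\end{lemma}
\begin{proof}
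Applying the section and listing $x$ first is a contracting homotopy. For the last claim, choose $a\in A$ and use the rule for the unique element of $W(\{a,x\})$.
\end{proof}

\begin{lemma}\label{compare}
Let $W$ be $1$-extensible. Then $[n]\mapsto W([n])$ is extensible, $|W|$ is simply connected, and $\widetilde H_n(|W|;\Q)\cong h_{n+1}(W)$ naturally in $W$.
\end{lemma}
\begin{proof}
To obtain ordered extension rules, place $x$ immediately after its predecessor in $A$, or first if it has none. There is one vertex and one edge $\gamma$, and any triangle gives $\gamma^2=\gamma$, so $|W|$ is simply connected.

Consider the double complex $C(W_{\{1,\dots,p\}})_q$ with $p,q\geq0$. By Lemma \ref{acyclic} and the exactness of rational coinvariants, it is exact in the $q$-direction for $p\geq1$ and in the $p$-direction for $q\geq1$. So its two edges have the same homology. These are $C(W)$ and the augmented chain complex of $|W|$, shifted by one.
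\end{proof}

\begin{defin}[Tree Species]
Let $N$ be a species. An element of $\Tr(N)(A)$ is an isomorphism class of finite trees with leaf set $A$, in which every other vertex (a \textbf{node}) has valence at least $3$ and is labelled by an element of $N$ on its set of edges. For $|A|\leq1$ there is one such tree, with no edges. To restrict to $A'\subset A$, take the subtree spanned by $A'$, restrict the labels, and erase the nodes of valence $2$. The trees with at most one node form a copy of $N$ in $\Tr(N)$, and this provides the base point.
\end{defin}

\begin{prop}\label{trees}
If $N$ is $3$-extensible, then $\Tr(N)$ is good and the inclusion induces an isomorphism $h_*(N)\cong h_*(\Tr(N))$.
\end{prop}
\begin{proof}
We first give the extension rules. If $A=\{a\}$, attach $x$ at a new node on the edge ending at $a$, labelled by the base point; if $B=\{a\}$ there is no choice to make. Now let $|A|\geq2$, and let $v$ be the node adjacent to $x$. If $v$ has valence at least $4$, then it is a node of the tree on $A$, and so of the tree on $B$. Attach $x$ there and apply the rule of $N$ to the labels. If $v$ has valence $3$, then it subdivides an edge of the tree on $A$. Fix an endpoint $u$ of this edge. In the tree on $B$ the edge becomes a path, and we insert $v$, with its label, in the edge of that path adjacent to $u$. All these rules commute with restriction. To extend a tree on $A$ to $A\sqcup J$, replace a fixed leaf $a$ by a node, labelled by the base point, carrying the leaves $\{a\}\sqcup J$, and erase this node if it has valence less than $3$. So $\Tr(N)$ is good.

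For $A\neq\varnothing$ let $V(A)=\Q\Tr(N)(A)$. Let $V^{\mathrm l}(A)$ and $V^{\mathrm n}(A)$ be spanned by the trees with a marked leaf and with a marked node respectively. Let $V^{\mathrm e}(A)$ be spanned by the trees with a marked oriented edge, where reversing the orientation changes the sign. Set all four to zero at $\varnothing$. Under restriction, a marked vertex is sent to zero unless it survives as a vertex. A marked edge is sent to the edge containing it, or to zero if it lies outside the spanned subtree. The augmented cellular cochain complexes of the trees form an exact sequence
\begin{equation}\label{ses}
0\to V\to V^{\mathrm l}\oplus V^{\mathrm n}\to V^{\mathrm e}\to0 .
\end{equation}
It is compatible with restriction, because the two outgoing edges at an erased node cancel. We compute the homology of the last three presheaves in turn.

The complex $C(V^{\mathrm l})$ is a shift of $C(\Tr(N)_{\{r\}})$, so it is acyclic by Lemma \ref{acyclic}. Let $R$ be the quotient of $C(\Tr(N)_{\{r\}})$ by its degree $0$ part. This is the complex of trees with a root $r$ and at least one other leaf. Its homology is $\Q$ in degree $1$, generated by the tree with a single edge.

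Cutting at the marked edge gives $C(V^{\mathrm e})=(R\otimes R)\otimes_{\Sigma_2}\sgn$. Its homology is concentrated in degree $2$.

Filter $C(V^{\mathrm n})$ by the valence $k\geq3$ of the marked node. This filtration is finite in each degree, and its graded pieces are $\Q N(\{1,\dots,k\})\otimes_{\Sigma_k}R^{\otimes k}$. So the inclusion $C(N)_{\geq3}\to C(V^{\mathrm n})$ of the trees with one node is a quasi-isomorphism.

The long exact sequence of (\ref{ses}) now gives the claim in degrees $\geq3$. In lower degrees both sides vanish.
\end{proof}

\begin{defin}[Link Species]
For a species $W$ put $\Lk(W)(B)=\prod_{b\in B}W(B\setminus\{b\})$. Restriction to $B'\subset B$ keeps the factors with $b\in B'$ and restricts them.
\end{defin}

\begin{prop}[``Links suspend'']\label{links}
If $W$ is good, then $\Lk(W)$ is $3$-extensible and $h_{k+1}(\Lk(W))\cong h_k(W)$.
\end{prop}
\begin{proof}
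Let $w\in\Lk(W)(A\sqcup\{x\})$ with $|A|\geq3$, and fix $a\in A$. We define the rule one factor at a time. At $b\in A$ use the rule for $w_b$. At $b\in B\setminus A$ use the rule for the unique element of $W(\{a,x\})$. At $x$ use the natural extension of $w_x$ from $A$ to $B$.

The base point gives a splitting $\Q W=\Q\oplus\overline W$, where $\overline W$ is the kernel of the augmentation. Hence
\[
\Q\Lk(W)(B)=\bigoplus_{P\subset B}\ \bigotimes_{b\in P}\overline W(B\setminus\{b\}).
\]
Deleting a point of $P$ applies the augmentation to its factor, and so kills the summand indexed by $P$. Therefore $C(\Lk(W))$ is the direct sum over $p\geq0$ of the complexes $C(V_p)\otimes_{\Sigma_p}\sgn$, shifted up by $p$, where
\[
V_p(J)=\bigotimes_{b\in P}\overline W\big((P\setminus\{b\})\sqcup J\big),\qquad P=\{1,\dots,p\}.
\]
For $p=0$ this complex is acyclic. For $p\geq2$, $V_p$ is a direct summand of $\bigotimes_{b\in P}\Q W_{P\setminus\{b\}}$. Each factor satisfies the hypothesis of Lemma \ref{acyclic}, hence so does the tensor product, and $C(V_p)$ is acyclic. The term $p=1$ is the shift of $C(\overline W)$, whose homology is $h_*(W)$.
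\end{proof}

\begin{exam}\label{spheres}
Let $N_2(A)$ consist of the base point together with, when $|A|=3$, the two cyclic orders on $A$. This species is $3$-extensible, since on four or more points there is only the base point. The difference of the two cyclic orders spans $C(N_2)_{\geq3}$. Define
\[
N_{n+1}=\Lk(\Tr(N_n)).
\]
By Propositions \ref{trees} and \ref{links}, each $N_n$ is $3$-extensible and $h_*(N_n)$ is $\Q$ in degree $n+1$. By Lemma \ref{compare}, $|\Tr(N_n)|$ is a simply connected rational homology $n$-sphere. The rational Hurewicz theorem then provides a rational equivalence $S^n\to|\Tr(N_n)|$.
\end{exam}

\begin{theo}\label{suspensions}
The suspension of every connected finite complex is the homotopy type of a countable $\aleph_0$-categorical theory. In particular this holds for $S^n$ when $n\geq2$.
\end{theo}
\begin{proof}
Let $K=\Sigma K_0$. Choose a homogeneous basis $c_1,\dots,c_r$ of $\widetilde H^*(K;\Q)$, with $c_i$ of degree $n_i\geq2$. The rationalization of $\Omega S^{n}$ is a product of Eilenberg--Mac\,Lane spaces, one of which is $K(\Q,n-1)$. Since $K_0$ is finite, $[K_0,(\Omega S^n)_\Q]$ is the rationalization of the nilpotent group $[K_0,\Omega S^n]$ \cite[Chapter II]{HMR}. So a non-zero multiple of $c_i$ is pulled back along some map $K\to S^{n_i}$. The sum of these maps is a rational equivalence $K\to\bigvee_iS^{n_i}$.

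Suppose $r\geq1$. Let $N$ be the species with $N(A)=\coprod_iN_{n_i}(A)$ for $|A|\geq3$, based in the first summand. It is $3$-extensible and $h_*(N)=\bigoplus_ih_*(N_{n_i})$. Let $S$ be the extensible semi-simplicial set associated to $\Tr(N)$. By Proposition \ref{trees} and Lemma \ref{compare}, the maps of Example \ref{spheres} combine to a rational equivalence $\bigvee_iS^{n_i}\to|S|$. If $r=0$, let $S$ have one simplex in each dimension.

In either case we have a rational equivalence $K\to|S|$ between simply connected spaces of finite type. Its homotopy fibre is connected, and by Serre's finiteness theorem its homotopy groups are finite. Now apply Proposition \ref{covers} and Theorem \ref{fraisse}.
\end{proof}

\begin{remark}
By Corollary \ref{countable}, no sphere is the homotopy type of a stable theory. Since $S^n$ is simply connected for $n\geq2$, the homotopy type of a theory can detect instability even when its Lascar group is trivial.
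\end{remark}

We end with three questions that our methods leave open.
\begin{enumerate}
\item Is every simply connected finite complex the homotopy type of a first-order theory? We do not know this for $\mathbb{CP}^2$. By Proposition \ref{covers} it would suffice to find a rational equivalence to a simply connected extensible semi-simplicial set.
\item Does Corollary \ref{products} hold for simple theories? If so, their higher homotopy groups are compact.
\item For stable $T$, how are the homology groups of \cite{GKK} related to the homotopy types of the expansions of $T$ by constants?
\end{enumerate}

\begin{thebibliography}{DMW}

\bibitem[AN]{AN} S.~A. Adeleke and P.~M. Neumann, \emph{Relations related to betweenness: their structure and automorphisms}, Mem. Amer. Math. Soc. \textbf{131} (1998).

\bibitem[AM]{AM} M.~Artin and B.~Mazur, \emph{Etale homotopy}, Lecture Notes in Math. 100, Springer, 1969.

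\bibitem[BH]{BH} C.~Barwick and P.~Haine, \emph{Pyknotic objects, I. Basic notions}, arXiv:1904.09966.

\bibitem[CCY]{CCY} T.~Campion, G.~Cousins and J.~Ye, \emph{Classifying spaces and the Lascar group}, J. Symb. Log. \textbf{86} (2021).

\bibitem[CY]{CY} T.~Campion and J.~Ye, \emph{Homotopy types of abstract elementary classes}, J. Pure Appl. Algebra \textbf{225} (2021).

\bibitem[CK]{CK} C.~C. Chang and H.~J. Keisler, \emph{Model theory}, third edition, North-Holland, 1990.

\bibitem[DMW]{DMW} B.~Duchesne, N.~Monod and P.~Wesolek, \emph{Kaleidoscopic groups: permutation groups constructed from dendrite homeomorphisms}, Fund. Math. \textbf{247} (2019).

\bibitem[El]{El} G.~Ellis, \emph{Spaces with finitely many non-trivial homotopy groups all of which are finite}, Topology \textbf{36} (1997).

\bibitem[GKK]{GKK} J.~Goodrick, B.~Kim and A.~Kolesnikov, \emph{Homology groups of types in stable theories and the Hurewicz correspondence}, Ann. Pure Appl. Logic \textbf{168} (2017).

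\bibitem[Ha]{Ha} P.~J. Haine, \emph{Classifying anima of condensed $\infty$-categories of points}, arXiv:2602.21330.

\bibitem[HMR]{HMR} P.~Hilton, G.~Mislin and J.~Roitberg, \emph{Localization of nilpotent groups and spaces}, North-Holland, 1975.

\bibitem[Hr]{Hr} E.~Hrushovski, \emph{Groupoids, imaginaries and internal covers}, Turkish J. Math. \textbf{36} (2012).

\bibitem[JT]{JT} A.~Joyal and M.~Tierney, \emph{Quasi-categories vs Segal spaces}, Contemp. Math. \textbf{431} (2007).

\bibitem[KM]{KM} W.~Kubi\'s and D.~Ma\v{s}ulovi\'c, \emph{Kat\v{e}tov functors}, Appl. Categ. Structures \textbf{25} (2017).

\bibitem[MY]{MY} C.~Mair and L.~Ye, \emph{Conceptual completeness and exodromy}, arXiv:2612.03942.

\bibitem[Mak]{Mak} M.~Makkai, \emph{First order logic with dependent sorts, with applications to category theory}, preprint, 1995.

\bibitem[Man]{Man} E.~Manes, \emph{A triple theoretic construction of compact algebras}, in Seminar on Triples and Categorical Homology Theory, Lecture Notes in Math. 80, Springer, 1969.

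\bibitem[May]{May} J.~P. May, \emph{Simplicial objects in algebraic topology}, Van Nostrand, 1967.

\bibitem[RS]{RS} C.~P. Rourke and B.~J. Sanderson, \emph{$\Delta$-sets I: homotopy theory}, Quart. J. Math. Oxford \textbf{22} (1971).

\bibitem[Sh]{Sh} S.~Shelah, \emph{Classification theory and the number of non-isomorphic models}, second edition, North-Holland, 1990.

\bibitem[Th]{Th} R.~W. Thomason, \emph{Homotopy colimits in the category of small categories}, Math. Proc. Cambridge Philos. Soc. \textbf{85} (1979).

\bibitem[Ts]{Ts} D.~Tsementzis, \emph{First-order logic with isomorphism}, arXiv:1603.03092.

\end{thebibliography}

\end{document}
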